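\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\ah}{{\mathfrak a}}
\newcommand{\be}{{\mathfrak b}}
\newcommand{\el}{{\mathfrak l}}
\newcommand{\me}{{\mathfrak m}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\te}{{\mathfrak t}}
\newcommand{\ut}{{\mathfrak u}}
\newcommand{\N}{{\mathfrak N}}
\newcommand{\tri}{{\mathfrak{sl}}_2}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
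\newcommand{\lb}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\omin}{\co_{\sf min}}
\newcommand{\bomin}{\ov{\co_{\sf min}}}
\newcommand{\reg}{{\sf reg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spe}{Spec}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Projections of symplectic singularities]
{Projections of symplectic singularities and spherical nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(Y,o)$ be an isolated symplectic singularity of dimension $d$. We prove that the limits
at $o$ of tangent vectors to $Y$ fill a cone of dimension $2d-1$, the largest possible value.
Equivalently, $Y\setminus\{o\}$ can be immersed in $\BC^{2d-1}$, but not in $\BC^{2d-2}$.
In particular, the embedding dimension of $Y$ is at least $2d-1$. For the minimal nilpotent
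orbit, this is the known fact that the secant defect equals $1$. We deduce that if a
symplectic variety is embedded in codimension $c$, then every component of its singular locus
has codimension at most $c+1$. The main step is a new characterisation of spherical nilpotent
orbits: the symplectic form of a singularity has a bounded primitive if and only if, up to a
smooth factor, the singularity is a cover of the closure of such an orbit.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\noindent
Let $(Y,o)\subset(\BC^n,0)$ be a normal analytic germ of dimension $d>0$. Following
Beauville~\cite{be00}, it is called a {\it symplectic singularity} if the smooth part
$Y_\reg$ carries a holomorphic symplectic form $\omega$ that extends to a resolution of $Y$.
It is {\it isolated} if $\Sing Y=\{o\}$. The basic isolated example is $\bomin$, the closure
of the minimal nilpotent orbit of a simple Lie algebra. There are many others, and no
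classification is known. In this article, we determine how far an isolated symplectic
singularity can be projected without ramification.

The relevant invariant is the {\it tangent variety}
\[
 \Tan(Y,o)=\{\lim v_i \mid v_i\in T_{y_i}Y,\ y_i\in Y_\reg,\ y_i\to o\}\subset\BC^n ,
\]
which is Whitney's cone $C_4$~\cite{wh65}. It is an algebraic cone of dimension at most
$2d-1$. If $Y$ is the cone over a smooth projective variety, then $\Tan(Y,o)$ is the cone over
its tangential variety. For $Y=\bomin$, the tangential and secant varieties coincide, and the
secant defect equals $1$ by a theorem of Kaji, Ohno, and Yasukura~\cite{koy99}. That is,
\begin{equation}\label{eq:koy}
   \dim\Tan(\bomin,0)=2\dim\omin-1 .
\end{equation}
This secant variety governs the projections of $\omin$ studied by Panyushev in~\cite{pa21}.
For other cones of highest weight vectors, the defect can be as large as $8$, even when the
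secant variety is proper~\cite{kaji99}. For a nilpotent orbit $\co$ of complexity $c(\co)$
and rank $r(\co)$, the defect is $2c(\co)+r(\co)$~\cite{pa24}. These results depend on a
transitive group action. Our first theorem shows that \eqref{eq:koy} holds without any
group.

\begin{thm}\label{thm:main}
If $(Y,o)$ is an isolated symplectic singularity of dimension $d$, then
\[ \dim\Tan(Y,o)=2d-1 . \]
A holomorphic map germ $(Y,o)\to(\BC^N,0)$ that is an immersion outside $o$ exists if and only
if $N\ge 2d-1$. In particular, the embedding dimension of $(Y,o)$ is at least $2d-1$.
\end{thm}

Beauville proved that the singular locus of a symplectic local complete intersection has
codimension at most $3$~\cite[Prop.\,1.4]{be00}, and Namikawa excluded codimension
$3$~\cite{na01}. By analogy with Hartshorne's conjecture on complete intersections, one expects
a bound in terms of the embedding codimension alone. Theorem~\ref{thm:main} provides one,
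and normality is not required.

\begin{thm}\label{thm:codim}
Let $Y$ be an irreducible subvariety of codimension $c$ in a smooth algebraic variety, and
suppose that $Y_\reg$ carries a symplectic form. Then each irreducible component of\/ $\Sing Y$
has codimension at most $\max\{3,c+1\}$ in $Y$. If $Y$ has symplectic singularities, then this
codimension is at most $c+1$.
\end{thm}

In the first assertion, the value $c+1$ is attained for every odd $c$, see
Example~\ref{ex:sharp}.

The proofs rest on a description of the singularities that could violate these bounds. A
holomorphic $1$-form $\lb$ on $Y_\reg$ is said to be {\it bounded} if $|\lb(v)|\le K|v|$ for
some constant $K$ and all tangent vectors $v$ at smooth points near $o$. This does not depend on
the embedding in $\BC^n$. If $d\lb=\omega$, then $\lb$ is called a {\it primitive} of $\omega$.
Primitives always exist, and if Theorem~\ref{thm:main} failed for $Y$, then they would be
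bounded. This turns out to be a very restrictive condition, also for non-isolated
singularities. By a {\it cover of\/} $\ov\co$, we mean the variety $\spe\BC[\tilde\co]$, where
$\tilde\co\to\co$ is a connected finite unramified covering of the nilpotent orbit $\co$.

\begin{thm}\label{thm:bounded}
For an arbitrary symplectic singularity $(Y,o)$, the following are equivalent:
\begin{itemize}
\item[\sf (i)] some primitive of $\omega$ is bounded;
\item[\sf (ii)] every primitive of $\omega$ is bounded;
\item[\sf (iii)] $(Y,o)$ is symplectically isomorphic to the germ of\/ $\BC^{2k}\times X$ at
the vertex, where $X$ is a cover of $\ov\co$ and $\co$ is a {\bf spherical} nilpotent orbit
in a semisimple Lie algebra.
\end{itemize}
If these conditions hold and the singularity is isolated, then $(Y,o)\simeq(\bomin,0)$ for
some simple Lie algebra.
\end{thm}

Here $X$ is allowed to be a point. The closest earlier results are two characterisations of
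nilpotent orbits. Beauville showed that an isolated symplectic singularity with smooth
projective tangent cone is $\bomin$~\cite{be00}. This is a special case of
Theorem~\ref{thm:bounded}, see Remark~\ref{rmk:beauville}. Namikawa characterised nilpotent
orbit closures and their covers among {\it conical\/} symplectic varieties in terms of the
degrees of generators~\cite{na16,na17}. We do not assume a $\BC^*$-action, and the recent work
on Kaledin's conjecture that such an action always exists (see e.g.~\cite{xz26}) is not used.

\noindent
Two further consequences are obtained in Section~\ref{sect:applic}.
\begin{itemize}
\item In a smooth Poisson variety, the boundary of an algebraic symplectic leaf of codimension
$c$ has codimension at most $\max\{3,c+1\}$ in the closure of the leaf.
\item For a symplectic variety embedded in codimension $c$, the locus where the conditions of
Theorem~\ref{thm:bounded} fail has no components of codimension greater than $c+1$.
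\end{itemize}

\underline{Main notation}. The ground field is $\BC$. For a semisimple Lie algebra $\g$,
\begin{itemize}
\item[--] $G$ is the simply connected group with Lie algebra $\g$, and $T\subset B$ are a
maximal torus and a Borel subgroup; $\be=\te\oplus\ut$ is the Lie algebra of $B$;
\item[--] $P$ is the character lattice of $T$; if $\gamma$ is a root, then $\gamma^\vee$ is the
coroot, $e_\gamma$ is a root vector, and $SL_2(\gamma)\subset G$ is the corresponding subgroup;
\item[--] $\Phi$ is the Killing form, which identifies $\g$ with $\g^*$;
\item[--] $\N\subset\g$ is the nilpotent cone, and $\g^x$ is the centraliser of $x\in\g$.
\end{itemize}

\section{Recollections on differential forms, singularities, and nilpotent orbits}
\label{sect:prelim}

\subsection{Tangent vectors and bounded forms}
The closure of $\BP(TY_\reg)$ in $Y\times\BP^{n-1}$ is an analytic set of pure dimension
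$2d-1$. Its fibre over $o$ is nowhere dense in it, and $\Tan(Y,o)$ is the cone over this
fibre. Hence
\begin{equation}\label{eq:upper}
  \dim\Tan(Y,o)\le 2d-1 .
\end{equation}
The next lemma is a geometric form of a familiar relation between analytic spread and integral
dependence, cf.~\cite{mc80}.

\begin{lm}\label{lm:extension}
Let $Y$ be a connected normal complex space of dimension $d$, let $F:Y\to\BC^{d+c}$ be a
holomorphic map that is generically an immersion, and let $Z\subset Y$ be a closed analytic
subset of codimension at least $c+2$. Let $\alpha$ be a holomorphic $1$-form on $Y_\reg$.
If an inequality
\begin{equation}\label{eq:F-bound}
   |\alpha(v)|\le K\,|dF(v)|, \qquad v\in TY_\reg ,
\end{equation}
holds near each point of\/ $Y\setminus Z$, then such an inequality holds near each point of $Y$.
\end{lm}
\begin{proof}
Let $U\subset Y_\reg$ be the open set where $F$ is an immersion. Let $Q$ be the normalisation
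of the closure of
\[
  \{(y,[dF(v)])\mid y\in U,\ 0\ne v\in T_yY\}\subset Y\times\BP^{d+c-1}.
\]
It has pure dimension $2d-1$ and is proper over $Y$. Over $U$, the rule
$dF(v)\mapsto\alpha(v)$ defines a holomorphic section of the hyperplane bundle on $Q$, whose
norm is $|\alpha(v)|/|dF(v)|$. By assumption, this section is locally bounded outside the
preimage of $Z$, so it extends there. The preimage of $Z$ has dimension at most
$(d-c-2)+(d+c-1)=2d-3$. As $Q$ is normal, the section extends to all of $Q$. By properness, it
is bounded over compact subsets of $Y$.
\end{proof}

Note that \eqref{eq:F-bound} is automatic near a smooth point at which $F$ is an immersion.
Suppose that it holds near $o$ for the differentials of all coordinates of $\BC^n$. Passing to
the limit, we see that the linear map $dF_o$ has no nontrivial zeros on $\Tan(Y,o)$. This gives

\begin{cl}\label{cl:tan}
If\/ $Y\setminus Z$ is smooth and $F$ is an immersion on it, then \eqref{eq:F-bound} holds
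locally on $Y$ for every $\alpha$, and\/ $\dim\Tan(Y,y)\le d+c$ for all $y\in Y$.
\end{cl}

\subsection{Symplectic singularities}
By normality, $\omega$ defines a Poisson bracket on the holomorphic functions on $Y$, and every
holomorphic vector field on $Y_\reg$ defines a derivation of them. We need the following facts.
\begin{itemize}
\item[(S1)] Symplectic singularities are rational~\cite[Prop.\,1.3]{be00}.
\item[(S2)] A normal variety with symplectic smooth part has symplectic singularities if its
singular locus has codimension at least $4$~\cite{fl88}.
\item[(S3)] A symplectic singularity is the product of $(\BC^{2k},0)$ and a {\it slice}, which
is either a point or a symplectic singularity whose maximal ideal is a Poisson ideal. This is
Weinstein's splitting theorem~\cite{we83}. His proof applies to analytic germs, because their
derivations integrate to local flows.
\item[(S4)] A variety with symplectic singularities has finitely many symplectic leaves, and they
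are locally closed subvarieties~\cite{ka06}. Hence, at a general point of a component of the
singular locus of codimension $k$, the slice is an isolated symplectic singularity of
dimension $k$.
\end{itemize}

The local exactness of $\omega$ is essentially known, cf.~\cite{ka06}. We include a proof for
analytic germs.

\begin{lm}\label{lm:exact}
For any symplectic singularity $(Y,o)$, the form $\omega$ has a primitive near $o$.
\end{lm}
\begin{proof}
Let $f:W\to Y$ be a projective resolution such that $E=f^{-1}(o)$ is a divisor with simple
normal crossings. Write $\Omega^p$ for the sheaf of holomorphic $p$-forms on $W$,
$\mathcal Z^p$ for the subsheaf of closed forms, and $H^i(\mathcal F)$ for
$(R^if_*\mathcal F)_o$. By (S1), $H^1(\Omega^0)=H^2(\Omega^0)=0$. The obstruction to finding a
holomorphic primitive of $\omega$ near $E$ lies in $H^1(\mathcal Z^1)$. The sequence
$0\to\BC\to\Omega^0\to\mathcal Z^1\to0$ embeds this group in $H^2(E,\BC)$, and the
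obstruction becomes the de~Rham class of $\omega$. This class belongs to $F^2H^2(E,\BC)$,
where $F^\bullet$ is the Hodge filtration.

By the exponential sequence, $H^2(E,\BZ)$ consists of Chern classes of line bundles. As $E$ is
projective, it is spanned by classes pulled back from projective spaces. Therefore the mixed
Hodge structure on $H^2(E)$ is pure of type $(1,1)$, and $F^2H^2(E,\BC)=0$.
\end{proof}

\subsection{Nilpotent orbits and their covers}\label{subs:covers}
Let $\co=G{\cdot}e$ be a nonzero nilpotent orbit, $\{e,h,f\}$ an $\tri$-triple, and
$\g=\bigoplus_i\g(i)$ the grading by the eigenvalues of $\ad h$. The orbit is {\it spherical\/}
if $B$ has a dense orbit in it. In this case, $B$ has finitely many orbits in
$\co$~\cite{br86,vi86}. By Panyushev's criterion~\cite{pa94},
\begin{equation}\label{eq:height}
  \co \text{ is spherical } \ \Longleftrightarrow\ \g(i)=0 \text{ for all } i\ge4 .
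\end{equation}

Let $X=\spe\BC[\tilde\co]$ be a cover of $\ov\co$ and $\mu:X\to\ov\co$ the natural finite
$G$-morphism. The Kirillov--Kostant form makes $X$ a variety with symplectic singularities,
see~\cite[Lemma\,2.5]{lo21}. By results of Brylinski and Kostant~\cite{bk94}, there is a
$\BC^*$-action on $X$ that commutes with $G$ and satisfies $\mu(s{\cdot}x)=s^2\mu(x)$. It
contracts $X$ to the {\it vertex} $o$, the unique point of $\mu^{-1}(0)$. The form $\omega$ has
weight $2$, and the functions of weight $2$ form a semisimple Lie algebra under the Poisson
bracket.

\section{The Liouville form of a nilpotent orbit}
\label{sect:liouville}

\noindent
The symplectic form on $\co$ is given by $\omega_x([a,x],[b,x])=\Phi(x,[a,b])$. Its
contraction with the Euler vector field is a primitive $\lb_\co$, called the {\it Liouville
form}. For $x\in\co$ and $\eta\in\g$, one has
\begin{equation}\label{eq:liouville}
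  [\eta,x]=x \quad\Longleftrightarrow\quad \lb_\co(v)=\Phi(\eta,v) \ \text{ for all } v\in[\g,x].
\end{equation}
Indeed, the implication `$\Rightarrow$' follows from the invariance of $\Phi$, and either
condition determines $\eta$ modulo $\g^x=[\g,x]^\perp$. These conditions do not change if $x$
is rescaled. Therefore, $\lb_\co$ is bounded near $0\in\g$ if and only if there is a bounded
subset of $\g$ that contains a solution of $[\eta,x]=x$ for every $x\in\co$.

\begin{thm}\label{thm:spherical}
The form $\lb_\co$ is bounded if and only if $\co$ is spherical.
\end{thm}
\begin{proof}
{\it\bfseries ``if'' part}: Take a norm on $\g$ that is invariant under a maximal compact
subgroup of $G$. Let $x\in\co$ and $v\in[\g,x]$. The compact subgroup is transitive on $G/B$,
so we may assume that $v\in\be$. Let $x_1,\dots,x_r$ be representatives of the $B$-orbits in
$\co$. The homotheties form a connected group that permutes these orbits, so it preserves each of
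them. Hence there are $\eta_j\in\be$ with $[\eta_j,x_j]=x_j$. If $x=b{\cdot}x_j$ with $b\in B$,
then $b{\cdot}\eta_j\in\eta_j+\ut$. Since $\Phi(\ut,\be)=0$, we get
\[
   \lb_\co(v)=\Phi(b{\cdot}\eta_j,v)=\Phi(\eta_j,v).
\]
There are finitely many $\eta_j$, so $\lb_\co$ is bounded.

{\it\bfseries ``only if'' part}: Fix $a\in\g(2)$ and set $x_t=\exp(t\ad a)e$. By assumption,
there is a bounded family $\{h_t\}_{t\in\BC}$ with $[h_t,x_t]=2x_t$. Here
\[
  h_t=\exp(t\ad a)\Bigl(h+\sum_{i\ge0}z_i(t)\Bigr), \qquad z_i(t)\in\g^e\cap\g(i).
\]
The components of $h_t$ in $\g(0)$ and $\g(2)$ are
\[
   h+z_0(t) \quad\text{and}\quad z_2(t)-t\bigl(2a+[z_0(t),a]\bigr).
\]
Set $u=[e,a]$. Applying $\ad e$ to the second component, we see that both $z_0(t)$ and
$t(2u+[z_0(t),u])$ are bounded. If $z$ is a limit point of $z_0(t)$ as $t\to\infty$, then
$[z,u]=-2u$. But $z$ lies in $\g^e\cap\g(0)$, so it commutes with $f$. It therefore preserves
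the non-degenerate quadratic form $u\mapsto\Phi(u,(\ad f)^4u)$ on $\g(4)$, and $u$ must be
isotropic. Since $[e,\g(2)]=\g(4)$ and $a$ is arbitrary, we conclude that $\g(4)=0$.

It follows that $\bigoplus_i\g(2i)=\g(-2)\oplus\g(0)\oplus\g(2)$. In this reductive algebra,
$\g(2)$ is the abelian nilradical of a parabolic subalgebra. By~\cite{rrs92}, we may assume
that $e=\sum e_{\beta_i}$ for strongly orthogonal roots $\beta_i$, and then
$h=\sum\beta_i^\vee$. For any root $\gamma$ of $\g$, Bessel's inequality gives
\[
  \gamma(h)=\sum_i(\gamma,\beta_i^\vee)\le\sum_i(\gamma,\beta_i^\vee)(\beta_i,\gamma^\vee)\le4 .
\]
Thus $\g(i)=0$ for all $i\ge4$, and \eqref{eq:height} applies.
\end{proof}

\begin{cl}\label{cl:iii-ii}
If $\co$ is spherical and $X$ is a cover of $\ov\co$, then every primitive of the symplectic
form of\/ $\BC^{2k}\times X$ near the vertex is bounded.
\end{cl}
\begin{proof}
The sum of $\mu^*\lb_\co$ and a primitive on $\BC^{2k}$ is bounded. Any other primitive differs
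from it by a closed $1$-form. Because of the $\BC^*$-action, the vertex has arbitrarily small
neighbourhoods whose smooth part is homotopy equivalent to $X_\reg$. The group $\pi_1(X_\reg)$
is a quotient of the finite group $\pi_1(\tilde\co)$. Hence the closed form is the differential
of a function. This function extends over the singular locus by normality, so its differential is
bounded.
\end{proof}

\section{Symplectic singularities with a bounded primitive}
\label{sect:bounded}

\noindent
Let $(Y,o)$ be a symplectic singularity of dimension $d$, with local ring $\ca$ and maximal ideal
$\me$. Throughout this section, we assume that $\me$ is a Poisson ideal and that $\lb$ is a
bounded primitive of $\omega$.

The space $\q=\me/\me^2$ is a Lie algebra. Choose $x_1,\dots,x_n\in\me$ that lift a basis of
$\q$, and use them to embed $Y$ in $\q^*$. Let $C\subset\q^*$ be the reduced tangent cone of $Y$
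at $o$. It has pure dimension $d$ and consists of the limits of sequences $t_iy_i$, where
$t_i\in\BC$, $y_i\in Y_\reg$, and $y_i\to o$. A derivation of $\ca$ that preserves $\me$ acts
on $\mathrm{gr}_\me\ca$ and preserves its nilradical. In particular, $C$ is a union of coadjoint
orbits and $\rr=\{a\in\q\mid a|_C=0\}$ is an ideal. Set
\[
     \g=\q/\rr .
\]
Then $C$ lies in $\g^*$ and spans it. Our first goal is to show that $\g$ is semisimple.

\subsection{The tangent cone}

\begin{lm}\label{lm:relation}
There are a derivation $D$ of\/ $\g$ and a bounded subset of\/ $\g$ such that, for every $u\in C$,
this subset contains an element $\eta$ with
\begin{equation}\label{eq:relation}
   \langle u,\,b+Db\rangle=\langle u,[\eta,b]\rangle \quad\text{for all } b\in\g .
\end{equation}
\end{lm}
\begin{proof}
Let $\xi$ be the vector field whose contraction with $\omega$ is $\lb$. The Lie derivative of
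$\omega$ along $\xi$ equals $\omega$, hence
\begin{equation}\label{eq:conformal}
   \xi\{a,b\}=\{\xi a,b\}+\{a,\xi b\}-\{a,b\}, \qquad a,b\in\ca .
\end{equation}
At a smooth point $y$, the covector $\lb_y$ is a linear combination of $dx_1,\dots,dx_n$ with
uniformly bounded coefficients. Therefore, there are bounded functions $c_j$ on $Y_\reg$ with
\begin{equation}\label{eq:xi}
   (\xi x_i)(y)=\sum_j c_j(y)\,\{x_j,x_i\}(y), \qquad i=1,\dots,n .
\end{equation}
Since $\{x_j,x_i\}\in\me$, this shows that $\xi(\me)\subset\me$. Hence $\xi$ acts on $\q$ and on
$\g$, and $D=\xi-\mathrm{id}$ is a derivation by \eqref{eq:conformal}. Let $u=\lim t_ky_k$.
Passing to a subsequence, we may assume that each $c_j(y_k)$ has a limit $c_j$. Evaluate
\eqref{eq:xi} at $y_k$, multiply by $t_k$, and take the limit. This yields
\eqref{eq:relation} with $\eta=\sum c_jx_j$.
\end{proof}

The next computation is modelled on~\cite[\S\,3]{be00}.

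\begin{lm}\label{lm:open-orbit}
Each irreducible component $C_1$ of $C$ contains a coadjoint orbit of dimension $d$.
\end{lm}
\begin{proof}
On the normalised blow-up of $\me$, take a component $E$ of the exceptional divisor that maps
onto $\BP(C_1)$. This map is finite. At a general point $p\in E$, the blow-up and its reduced
exceptional divisor are smooth, and $E\to\BP(\q^*)$ is an immersion. After renumbering the $x_i$,
we may assume that near $p$
\begin{itemize}
\item $x_1$ generates the pull-back of $\me$, and $x_1=t^m$ for a local equation $t$ of $E$;
\item $t$ and $u_i=x_i/x_1$ ($2\le i\le d$) are local coordinates.
\end{itemize}
The nearby points with $t\ne0$ are smooth points of $Y$. Let $\Lambda$ be the free module with
basis $dt/t,du_2,\dots,du_d$ over the local ring of $p$. All the $dx_i$ belong to $t^m\Lambda$,
and $dx_1,\dots,dx_d$ form a basis of $t^m\Lambda$. Since $\lb$ is bounded, its values on
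$t\,\partial/\partial t$ and $\partial/\partial u_i$ are $O(t^m)$. Hence $\lb\in t^m\Lambda$ and
$\omega=d\lb\in t^m\bigwedge^2\Lambda$. That is,
\[
  \omega=\sum_{i<j\le d}w_{ij}\,dx_i\wedge dx_j, \quad\text{where all } t^mw_{ij}
  \text{ are holomorphic at } p .
\]
Up to sign, the inverse of the skew-symmetric matrix $(t^mw_{ij})$ is
$(t^{-m}\{x_i,x_j\})_{i,j\le d}$. The latter is also holomorphic at $p$, so its value at $p$ is
invertible. This value is $(\langle u,[x_i,x_j]\rangle)_{i,j\le d}$, where
$u=\lim_{y\to p}y/x_1(y)\in C_1$. Thus the orbit of $u$ has dimension at least $d$, and it lies
in $C_1$ because the acting group is connected.
\end{proof}

\begin{prop}\label{prop:semisimple}
The Lie algebra $\g$ is semisimple, and all orbits in $C$ are nilpotent and spherical.
\end{prop}
\begin{proof}
Assume that $\g$ is not semisimple. The last nonzero term of the derived series of its radical
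is a $D$-stable abelian ideal. Let $\ah$ be a minimal nonzero $D$-stable ideal of $\g$ inside
it. Then $\ah$ is a simple module over the semi-direct product of $\g$ and $\BC D$. Write
$\bar b$ for the operator by which $b$ acts on $\ah$. The image of the semi-direct product in
$\mathfrak{gl}(\ah)$ is the sum of a semisimple algebra and, possibly, the scalars. The image
$\el$ of $\g$ contains its derived algebra, so it has the same form. Hence there is a Hermitian
inner product $(\ ,\ )$ on $\ah$ such that $\el$ is stable under taking adjoints.

Take any $u_0\in C$. Set $p=u_0|_\ah$, and let $a\in\ah$ be such that $p=(\,\cdot\,,a)$. As
$(\ad a)^2=0$, the one-parameter group generated by $a$ moves $u_0$ along the line
$u_0+\BC u$, where
\[
   \langle u,b\rangle=\langle u_0,[b,a]\rangle=(\bar b a,a), \qquad b\in\g .
\]
Since $C$ is a closed cone, $u\in C$. The trace form is non-degenerate on $\el$, so there is a
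unique $M\in\el$ such that $(\bar ba,a)=\tr(M\bar b)$ for all $b\in\g$. By uniqueness, $M$ is
self-adjoint. For this $u$, relation \eqref{eq:relation} reads
\[
   \tr(M\bar b)+\tr(M[\bar D,\bar b])=\tr(M[\bar\eta,\bar b]).
\]
Taking $\bar b=M$, we get $\tr M^2=0$, i.e., $M=0$. Thus $(\bar ba,a)=0$ for all $b$, which
means that the squared norm on $\ah^*$ has zero derivative at $p$ along the orbit of $p$.

This holds for every $p$ in the image of $C$ in $\ah^*$, and this image is a union of orbits.
Hence the entire function $t\mapsto p\circ\exp(t\bar b)$ has constant norm, so it is constant.
These $p$ span $\ah^*$, and therefore $\ah$ is central. Each $a\in\ah$ is then constant on
coadjoint orbits. By Lemma~\ref{lm:open-orbit}, it is constant on each component of $C$. So it
vanishes on $C$, and $a=0$. This is a contradiction.

Thus $\g$ is semisimple, and $D=\ad\delta$ for some $\delta\in\g$. After identifying $\g^*$ with
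$\g$, relation \eqref{eq:relation} becomes $[\delta-\eta,u]=u$. Hence every $u\in C$ is nilpotent.
Since $\eta$ stays bounded, the orbits in $C$ are spherical by Theorem~\ref{thm:spherical}.
\end{proof}

\subsection{From the tangent cone to the singularity}
We now combine formal linearisation, as in~\cite{we83}, with Moser's method.

\begin{prop}\label{prop:linear}
The cone $C$ is the closure of a nilpotent orbit $\co\subset\g$, and $(Y,o)$ is symplectically
isomorphic to the germ at the vertex of a cover of $\ov\co$.
\end{prop}
\begin{proof}
1$^o$. Let $\hat\ca$ be the completion of $\ca$. It is a normal domain. The Lie algebras
$\me/\me^k$ ($k\ge2$) are finite-dimensional and map onto $\g$. Applying Levi's theorem to them
successively, we lift $\g$ to a Lie subalgebra of $\hat\me\subset\hat\ca$. This gives a Poisson
homomorphism $\BC[[\g^*]]\to\hat\ca$. It is finite, because the initial forms of the lifted
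elements have no common zero on $C\setminus\{0\}$. The Hamiltonian action of $\g$ integrates to an
action of $G$ on each $\ca/\me^k$, and hence on $\hat\ca$.

If $a\in\hat\ca^G$, then the derivation $\{a,\cdot\}$ kills the image of $\BC[[\g^*]]$. As
$\hat\ca$ is a domain finite over this image, the derivation is zero. The bracket is generically
non-degenerate, so $a$ is a constant. Thus $\hat\ca^G=\BC$. In particular, the homogeneous
invariants of positive degree on $\g^*$ are mapped to zero. Therefore $\hat\ca$ is a finite module
over $\hat S$, the completion of $S=\BC[\N]$ at the origin.

2$^o$. Let $R\subset\hat\ca$ be the Poisson subalgebra of $G$-finite elements. Choose a
finite-dimensional $G$-submodule $V\subset R$ that generates $\hat\ca$ over $\hat S$. Since the
$G$-module $S$ has finite multiplicities, the $G$-finite part of $\hat S\otimes V$ is
$S\otimes V$. The surjection $\hat S\otimes V\to\hat\ca$ is onto on each isotypic component.
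Hence $R=SV$ is a finite $S$-module. For the same reason, the $G$-finite part of
$\hat R=\hat S\otimes_SR$ is $R$. The kernel of the surjection $\hat R\to\hat\ca$ is thus a closed
$G$-stable subspace with no nonzero $G$-finite elements, so it is zero.

Set $X=\spe R$. Since $R^G=\BC$, there is only one closed orbit in $X$. It follows that the
finite morphism $\mu:X\to\N$ has a single point $o$ over $0$, and that $\hat R\simeq\hat\ca$ is the
completed local ring at this point. So $X$ has dimension $d$ and is normal at $o$. Every non-empty
closed $G$-stable subset of $X$ contains $o$, hence $X$ is normal. The image of $\mu$ is an
irreducible closed $G$-stable subset of $\N$, i.e., the closure of an orbit $\co$ of dimension
$d$. Then $\mu^{-1}(\co)$ is a single orbit, and its complement has codimension at least $2$.
Thus $X$ is a cover of $\ov\co$. Its bracket is the standard one, because $\mu$ is Poisson.

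The homogeneous equations of $\ov\co$ are mapped to zero in $\hat\ca$, so they vanish on $C$.
Comparing dimensions, we get $C=\ov\co$.

3$^o$. By Artin's theorem~\cite{ar68}, for any $k$, our formal isomorphism agrees modulo $\me^k$
with an isomorphism of analytic germs $(X,o)\simeq(Y,o)$. Besides its own form $\omega$, the germ
$(X,o)$ then carries a form $\omega'$ coming from $Y$, and the two brackets agree modulo $\me^k$.
Take $k$ larger than twice the weights of homogeneous generators of $R$. Then the brackets of these
generators with respect to $\omega_s=s^{-2}s^*\omega'$ tend to their brackets with respect to
$\omega$ as $s\to0$. Hence we obtain a holomorphic family of symplectic forms
\[
   \omega_s=\omega+\sum_{j\ge1}s^j\omega^{(j)}, \qquad |s|\le1,
\]
on the smooth part of a neighbourhood of $o$. Here $\omega^{(j)}$ is closed and has weight $j+2$.
If $\varepsilon$ is the vector field generating the $\BC^*$-action, then
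$\omega^{(j)}=d\alpha^{(j)}$ for $\alpha^{(j)}=i_\varepsilon\omega^{(j)}/(j+2)$. Define vector
fields $v_s$ by
\[
   i_{v_s}\omega_s=-\sum_{j\ge1}js^{j-1}\alpha^{(j)} .
\]
They extend over the singular locus by normality. The coefficient of $s^{j-1}$ in $v_s$ has weight
$j>0$, so $v_s$ vanishes at $o$. Therefore the flow of $v_s$ is defined near $o$ for
$0\le s\le1$, and it transforms $\omega_0=\omega$ into $\omega_1=\omega'$.
\end{proof}

\begin{proof}[Proof of the equivalences in Theorem~\ref{thm:bounded}]
The implication {\sf (iii)}$\Rightarrow${\sf (ii)} is Corollary~\ref{cl:iii-ii}, and
{\sf (ii)}$\Rightarrow${\sf (i)} follows from Lemma~\ref{lm:exact}. If {\sf (i)} holds, then a
bounded primitive restricts to a bounded primitive on the slice in (S3). Applying
Propositions~\ref{prop:semisimple} and~\ref{prop:linear} to the slice, we obtain {\sf (iii)}.
\end{proof}

\section{Projections of isolated symplectic singularities}
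\label{sect:isolated}

\subsection{Covers with an isolated singularity}
Let $X$ be a cover of $\ov\co$. Write $\iota$ for the automorphism of $X$ given by $-1\in\BC^*$.
It preserves both $\mu$ and $\omega$.

\begin{lm}\label{lm:iota}
If $X\setminus\{o\}$ is smooth, then $\iota$ either is trivial or has no fixed points in
$X\setminus\{o\}$.
\end{lm}
\begin{proof}
Assume the contrary. Then $\mu(X^\iota)$ is a nonzero closed $G$-stable cone, so it contains a
$B$-eigenvector. Hence there is $y\in X^\iota$ with $\mu(y)=e_\gamma$, where $\gamma$ is the
highest root of a simple ideal of $\g$.

The torus $\tilde T=T\times\BC^*$ acts on $X$. The morphism $\mu$ is equivariant if $\tilde T$
acts on $e_\beta$ by the character $(\beta,2)$ and on $\te$ by $(0,2)$. The stabiliser $H$ of $y$
in $\tilde T$ has finite index in $\ker(\gamma,2)$. This kernel is connected unless
$\gamma\in2P$. In that case it has two components, and $\iota$ lies in the non-identity one.
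Thus $H=\ker(\gamma,2)$ in all cases.

Let $X_\gamma$ be the set of $x\in X$ such that $e_\gamma$ occurs in $\mu(x)$. It is a smooth
irreducible affine variety. The one-parameter subgroup $\rho(s)=(\gamma^\vee(s^{-1}),s)$ of $H$
has weight $2$ on $\te$ and weight $2-(\beta,\gamma^\vee)$ on $e_\beta$. The latter is positive
for $\beta\ne\gamma$. As $\mu$ is finite, $\rho$ contracts $X_\gamma$ to
$\mu^{-1}(\BC^*e_\gamma)$, which is a finite union of closed $\tilde T$-orbits. Since the quotient
of $X_\gamma$ by $\tilde T$ is connected, there is only one such orbit. By Luna's slice
theorem~\cite{lu73}, $X_\gamma\simeq\tilde T\times_HV$, where $V$ is an $H$-module with origin
$y$. All weights of $\rho$ in $V$ are positive.

Since $\iota$ is nontrivial, its $(-1)$-eigenspace in $T_yX$ is nonzero. This eigenspace is
symplectic and lies in $V$. As $\omega$ has $\rho$-weight $2$, all weights of $\rho$ in it
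equal $1$. Choose an $H$-stable line $\ell$ in this eigenspace, and extend its character to a
character $(\nu,j)$ of $\tilde T$. Then $j$ is odd.

Regard $\ell$ as a curve in $X$ through $y$. Its image $\mu(\ell)$ consists of nilpotent elements
and is not contained in $\BC e_\gamma$, so it is not contained in $\te\oplus\BC e_\gamma$. Hence,
for some root $\beta\ne\gamma$, the coefficient of $e_\beta$ is a nonzero function on $\ell$.
By $\rho$-equivariance, it is a monomial of degree $m=2-(\beta,\gamma^\vee)$. Comparing the
characters of $H$, we get
\[
   (\beta,2)=m(\nu,j)-k(\gamma,2) \quad\text{for some } k\in\BZ .
\]
As $j$ is odd, $m$ is even. Note that $\iota$ fixes the surface $SL_2(\gamma){\cdot}y$ pointwise.
Therefore $\ell$ and the tangent plane to this surface span a $3$-dimensional subspace
$W\subset T_yX$. There are two possibilities.

{\bf (I)} \ $m=4$. Then $\beta=-\gamma$, and $\nu$ is proportional to $\gamma$. Let $T_0$ be the
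identity component of $\ker\gamma\subset T$. It acts trivially on $W$, so
$\dim X^{T_0}\ge3$. But $\mu$ maps $X^{T_0}$ finitely to the nilpotent cone of
$\g^{T_0}=\te+\tri$, which is a surface. This is a contradiction.

{\bf (II)} \ $m=2$. Then $(\beta,\gamma^\vee)=0$ and $\beta=2\nu-(j-1)\gamma\in2P$. In
particular, $\beta$ is a long root of its simple ideal. Therefore the only roots in
$\BZ\beta+\BZ\gamma$ are $\pm\beta$ and $\pm\gamma$. Consider the group
\[
   A=\{(t,s)\in\tilde T\mid \beta(t)=\gamma(t)=1,\ s=(\beta/2)(t)\}\subset H .
\]
It commutes with $SL_2(\gamma)\times SL_2(\beta)$, and it acts on $\ell$ by the character
$s^{1+j}=1$. So it acts trivially on $W$. Let $X_1$ be the irreducible component of $X^A$ through
$y$. It is smooth outside $o$, contains $\ell$, and has dimension at least $3$. It is stable under
$SL_2(\gamma)\times SL_2(\beta)\times\BC^*$, and $\mu$ maps it finitely to the nilpotent cone of
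$\g^A$, which is $(\BC^2/{\pm1})\times(\BC^2/{\pm1})$. The proper invariant subvarieties of this
cone have dimension at most $2$, so the map is onto. Hence the normalisation of $X_1$ is
$(\BC^2\times\BC^2)/\Gamma$ for some $\Gamma\subset\{\pm1\}^2$, and $\iota$ acts on it as
$(-1,-1)$. Smoothness outside the vertex forces $\Gamma\subset\{\pm(1,1)\}$. Thus $\iota$ acts on
$X_1\setminus\{o\}$ either trivially or freely. But it fixes $y$ and is nontrivial on $\ell$.
This is again a contradiction.
\end{proof}

\begin{prop}\label{prop:isolated}
If a cover $X$ of $\ov\co$ has an isolated singularity at $o$, then $X\simeq\bomin$ for some
simple Lie algebra.
\end{prop}
\begin{proof}
By Lemma~\ref{lm:iota}, the cover $X'=X/\iota$ is smooth outside its vertex. The group
$\BC^*/\{\pm1\}$ acts freely on $X'\setminus\{o\}$, and the quotient $Z$ is a projective manifold
that is finite over $\BP(\ov\co)$. Let $L$ be the pull-back to $Z$ of the hyperplane bundle. Then
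$X'=\spe\bigoplus_{i\ge0}H^0(Z,L^i)$, and the Liouville form defines a contact structure on $Z$
with contact line bundle $L$. In particular, $Z$ is Fano. The morphism defined by $H^0(Z,L)$ is
finite, and the Lie algebra $H^0(Z,L)$ is semisimple, see Section~\ref{subs:covers}. By
Beauville's theorem~\cite[Theorem\,0.1]{be98}, a Fano contact manifold with these two properties is
$\BP(\omin)$ with its hyperplane bundle. (If $\dim Z=1$, this is obvious.) Hence
$X'\simeq\bomin$.

If $\iota$ were nontrivial, then $X\setminus\{o\}$ would be a connected unramified double covering of
$\omin$. This happens only in type $C$, and then $X$ is smooth~\cite[Prop.\,4.2]{be00}. So
$X=X'$.
\end{proof}

An isolated singularity has no smooth factor. Therefore Proposition~\ref{prop:isolated} yields the
last assertion of Theorem~\ref{thm:bounded}.

\subsection{The dimension of the tangent variety}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
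Assume that $F:(Y,o)\to(\BC^N,0)$ is an immersion outside $o$ and $N\le2d-2$. Apply
Corollary~\ref{cl:tan} with $Z=\{o\}$ and $c=N-d\le d-2$. It shows that every holomorphic $1$-form
on $Y\setminus\{o\}$ is bounded, and that
\begin{equation}\label{eq:small}
   \dim\Tan(Y,o)\le N\le 2d-2 .
\end{equation}
In particular, the primitive provided by Lemma~\ref{lm:exact} is bounded. By
Theorem~\ref{thm:bounded}, we have $(Y,o)\simeq(\bomin,0)$. Let $\{e,h,f\}$ be an $\tri$-triple
with $e\in\omin$. Since $h\in[\g,e]$, the cone $\Tan(\bomin,0)$ contains $\BC^*(G{\cdot}h)$. Here
$\dim\g(2)=1$, so that $d=\dim\g(1)+2$ and $\dim G{\cdot}h=2\dim\g(1)+2=2d-2$. The semisimple
orbit $G{\cdot}h$ is not conical. Hence $\dim\Tan(Y,o)\ge2d-1$, which contradicts
\eqref{eq:small}.

Thus no such $F$ exists for $N\le2d-2$. On the other hand, let $N=\dim\Tan(Y,o)$. The kernel of a
general linear map $\BC^n\to\BC^N$ meets $\Tan(Y,o)$ only at $0$. So it contains no nonzero tangent
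vector at smooth points near $o$, and the map is an immersion on the punctured germ. Hence
$N\ge2d-1$, and equality holds by \eqref{eq:upper}.
\end{proof}

\begin{ex}\label{ex:sharp}
Let $\omin\subset\g$ have dimension $d$. Every even $d\ge2$ occurs, already for
$\g=\mathfrak{sl}_{1+d/2}$. The cone over the secant variety of $\BP(\omin)$ has dimension
$2d-1$~\cite{koy99}. Therefore a general linear map $\g\to\BC^{2d-1}$ is finite and injective on
$\bomin$, and it is an immersion on $\omin$. The image has codimension $c=d-1$ and a symplectic
smooth part. Its singular locus is a point, of codimension $c+1$.
\end{ex}

\section{Some applications and complements}
\label{sect:applic}

\subsection{The codimension of the singular locus}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Set $d=\dim Y$. Assume that a component of $\Sing Y$ has codimension $k\ge\max\{4,c+2\}$.
After shrinking $Y$, it is the only component, and the ambient variety has an \'etale map to
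$\BC^{d+c}$. Let $\nu:\tilde Y\to Y$ be the normalisation. By (S2), $\tilde Y$ has symplectic
singularities. Apply Corollary~\ref{cl:tan} to the map $\tilde Y\to\BC^{d+c}$ and
$Z=\nu^{-1}(\Sing Y)$. It shows that $\nu$ is an immersion on $\tilde Y_\reg$, and that
$\dim\Tan(\tilde Y,y)\le d+c$ for all $y\in\tilde Y$.

Suppose that $\Sing\tilde Y$ has a component, of codimension $k'\ge k$, and let $y$ be a general
point of it. By (S3) and (S4), the germ $(\tilde Y,y)$ is the product of $\BC^{d-k'}$ and an
isolated symplectic singularity of dimension $k'$. Then Theorem~\ref{thm:main} gives
\[
   \dim\Tan(\tilde Y,y)=(d-k')+(2k'-1)>d+c ,
\]
which is impossible. So $\tilde Y$ is smooth and $\nu$ is an immersion. Hence, at a singular point,
$Y$ is a union of at least two smooth branches. Two such branches meet in codimension at most $c$ in
$Y$, and this contradicts $k\ge c+2$.

If $Y$ has symplectic singularities and is singular, then $c\ge1$, and $k$ is even by (S4). Therefore
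$k\le\max\{3,c+1\}$ implies $k\le c+1$.
\end{proof}

\begin{cl}\label{cl:leaf}
Let $\mathcal L$ be a symplectic leaf of codimension $c$ in a smooth Poisson variety, and suppose
that $\mathcal L$ is locally closed in the Zariski topology. Then each component of
$\ov{\mathcal L}\setminus\mathcal L$ has codimension at most $\max\{3,c+1\}$ in $\ov{\mathcal L}$.
\end{cl}
\begin{proof}
Assume that some component has larger codimension, and remove the others. Set
$Y=\ov{\mathcal L}$. On $Y_\reg$, the Poisson structure degenerates either along a divisor or
nowhere. Hence $Y_\reg$ is symplectic, so $Y_\reg=\mathcal L$. Thus our component is $\Sing Y$,
which contradicts Theorem~\ref{thm:codim}.
\end{proof}

\subsection{A purity theorem}
Say that a point of a variety with symplectic singularities is {\it of spherical type} if the
conditions of Theorem~\ref{thm:bounded} hold at it.

\begin{thm}\label{thm:purity}
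Let $Y$ be a variety with symplectic singularities, embedded in codimension $c$ in a smooth variety.
The set $Z$ of points that are not of spherical type is closed, and each component of $Z$ has
codimension at most $c+1$ in $Y$.
\end{thm}
\begin{proof}
Condition {\sf (i)} of Theorem~\ref{thm:bounded} is open and is preserved by Hamiltonian flows. So $Z$
is a closed union of leaves, and it is a subvariety by (S4). Let $y$ be a general point of a
component of codimension at least $c+2$, and take a primitive $\lb$ near $y$. By condition
{\sf (ii)}, it is bounded near each point outside $Z$. By Lemma~\ref{lm:extension}, it is bounded
near $y$. Hence $y\notin Z$, a contradiction.
\end{proof}

\begin{ex}
Suppose that $c\le2$ and that $Y$ has only $A_1$-singularities in codimension $2$. Then $Z$ has
codimension at least $4$, so it is empty. Take a singular slice, and let $\g$ and $\co$ be as in
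Section~\ref{sect:bounded}. The embedding dimension of the slice is at least $\dim\g$, whereas
$\dim\co\le\dim\be$. Hence $\dim\ut\le2$, i.e., $\g$ is $\tri$ or $\tri\oplus\tri$. In the second
case, the embedding dimension equals $\dim\g$, so the cover is trivial. Thus $Y$ is locally the
product of a manifold and at most two $A_1$-singularities.
\end{ex}

\begin{rmk}\label{rmk:beauville}
Suppose that $(Y,o)$ is an isolated symplectic singularity whose projective tangent cone $E$ is
smooth. The blow-up of $o$ is then a resolution. As in Lemma~\ref{lm:exact}, $\omega$ has a
holomorphic primitive $\lb$ on it. Since $E$ is Fano~\cite[3.2]{be00}, the pull-back of $\lb$ to $E$
is zero. In the notation of Lemma~\ref{lm:open-orbit}, this means that $\lb\in t\Lambda$ at every
point of $E$. Here $t\Lambda$ is generated by the $dx_i$, so $\lb$ is bounded. In this way,
Theorem~\ref{thm:bounded} contains the main theorem of~\cite{be00}.
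\end{rmk}

\begin{rmk}
The statement on immersions in Theorem~\ref{thm:main} is exact for every $Y$. We do not claim that the
resulting bound on the embedding dimension of a {\bf normal} germ is attained for $d\ge4$. It is
attained by the Kleinian singularities, and $\bomin\subset\mathfrak{sl}_3$ has embedding dimension
$2d$. Our arguments use the symplectic form in an essential way. They do not answer the question of
Lazarsfeld and Van de Ven~\cite{lv84} whether the secant defect is bounded for all smooth projective
varieties with a proper secant variety.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ar68} {\sc M.~Artin}. On the solutions of analytic equations,
{\it Invent. Math.}, {\bf 5}\,(1968), 277--291.

\bibitem{be98} {\sc A.~Beauville}. Fano contact manifolds and nilpotent orbits,
{\it Comment. Math. Helv.}, {\bf 73}\,(1998), 566--583.

\bibitem{be00} {\sc A.~Beauville}. Symplectic singularities,
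{\it Invent. Math.}, {\bf 139}\,(2000), 541--549.

\bibitem{br86} {\sc M.~Brion}. Quelques propri\'et\'es des espaces homog\`enes sph\'eriques,
{\it Manuscripta Math.}, {\bf 55}\,(1986), 191--198.

\bibitem{bk94} {\sc R.~Brylinski} and {\sc B.~Kostant}. Nilpotent orbits, normality, and
Hamiltonian group actions, {\it J. Amer. Math. Soc.}, {\bf 7}\,(1994), 269--298.

\bibitem{fl88} {\sc H.~Flenner}. Extendability of differential forms on non-isolated
singularities, {\it Invent. Math.}, {\bf 94}\,(1988), 317--326.

\bibitem{kaji99} {\sc H.~Kaji}. Homogeneous projective varieties with degenerate secants,
{\it Trans. Amer. Math. Soc.}, {\bf 351}\,(1999), 533--545.

\bibitem{koy99} {\sc H.~Kaji, M.~Ohno} and {\sc O.~Yasukura}. Adjoint varieties and their secant
varieties, {\it Indag. Math.} (N.S.), {\bf 10}\,(1999), 45--57.

\bibitem{ka06} {\sc D.~Kaledin}. Symplectic singularities from the Poisson point of view,
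{\it J. Reine Angew. Math.}, {\bf 600}\,(2006), 135--156.

\bibitem{lv84} {\sc R.~Lazarsfeld} and {\sc A.~Van de Ven}. ``Topics in the geometry of projective
space. Recent work of F.L.~Zak'', DMV Seminar {\bf 4}, Birkh\"auser, 1984.

\bibitem{lo21} {\sc I.~Losev}. Harish-Chandra bimodules over quantized symplectic singularities,
{\it Transform. Groups}, {\bf 26}\,(2021), 565--600.

\bibitem{lu73} {\sc D.~Luna}. Slices \'etales,
{\it M\'em. Soc. Math. France}, {\bf 33}\,(1973), 81--105.

\bibitem{mc80} {\sc S.~McAdam}. Asymptotic prime divisors and analytic spreads,
{\it Proc. Amer. Math. Soc.}, {\bf 80}\,(1980), 555--559.

\bibitem{na01} {\sc Y.~Namikawa}. A note on symplectic singularities, arXiv:math/0101028.

\bibitem{na16} {\sc Y.~Namikawa}. A characterization of nilpotent orbit closures among symplectic
singularities, arXiv:1603.06105.

\bibitem{na17} {\sc Y.~Namikawa}. A characterization of nilpotent orbit closures among symplectic
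singularities II, arXiv:1707.02825.

\bibitem{pa94} {\sc D.~Panyushev}. Complexity and nilpotent orbits,
{\it Manuscripta Math.}, {\bf 83}\,(1994), 223--237.

\bibitem{pa21} {\sc D.~Panyushev}. Projections of the minimal nilpotent orbit in a simple Lie
algebra and secant varieties, arXiv preprint, May 2021.

\bibitem{pa24} {\sc D.~Panyushev}. Nilpotent orbits and their secant varieties, arXiv:2412.20809.

\bibitem{rrs92} {\sc R.~Richardson, G.~R\"ohrle} and {\sc R.~Steinberg}. Parabolic subgroups with
abelian unipotent radical, {\it Invent. Math.}, {\bf 110}\,(1992), 649--671.

\bibitem{vi86} {\sc E.B.~Vinberg}. Complexity of actions of reductive groups,
{\it Funct. Anal. Appl.}, {\bf 20}\,(1986), 1--11.

\bibitem{we83} {\sc A.~Weinstein}. The local structure of Poisson manifolds,
{\it J. Differential Geom.}, {\bf 18}\,(1983), 523--557.

\bibitem{wh65} {\sc H.~Whitney}. Local properties of analytic varieties, in: {\it Differential and
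Combinatorial Topology}, Princeton Univ. Press, 1965, 205--244.

\bibitem{xz26} {\sc C.~Xu, Z.~Zhuang} and {\sc H.~Guenancia}. Stable degeneration, non-degenerate
forms, and Kaledin's conjecture, arXiv:2606.02401.

\end{thebibliography}
\end{document}
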